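\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CD}{\mathcal D}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
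\newcommand{\gP}{\mathfrak P}
\newcommand{\gJ}{\mathfrak J}
\newcommand{\barr}{\overline r}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\univ}{\mathrm{univ}}

\begin{document}
\title{Potential $l$-adic automorphy in arbitrary weight.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lifting theorem for $l$-adic Galois representations of CM fields which imposes no condition at $l$ and no self-duality. Its conclusion is that the representation has a Hecke eigenvector in the completed cohomology of $\GL_n$. We deduce that, for $l$ in a set of density one, every irreducible constituent of every weakly compatible system over a totally real or CM field is potentially automorphic in this sense. So, for $l$-adic automorphy, the irreducibility, regularity and odd self-duality hypotheses in the theorem of Barnet-Lamb, Gee, Geraghty and Taylor can all be removed. This covers abelian varieties of any dimension.
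\end{abstract}
\maketitle

\section*{Introduction.}

Let $F$ and $M$ be number fields. As in \cite{BLGGT}, continuous semi-simple representations
\[ r_\lambda:G_F\longrightarrow \GL_n(\overline M_\lambda), \]
indexed by the finite places $\lambda$ of $M$, form a {\em weakly compatible system} if the following hold for some finite set $S$ of places of $F$. Here $l$ is the prime below $\lambda$.
\begin{itemize}
\item At $v\notin S$ with $v\nmid l$ the representation $r_\lambda$ is unramified, and its Frobenius polynomial is an element of $M[X]$ which does not depend on $\lambda$.
\item At $v|l$ it is de Rham, and it is crystalline if $v\notin S$.
\item Its Hodge--Tate numbers do not depend on $\lambda$.
\end{itemize}
Barnet-Lamb, Gee, Geraghty and Taylor proved that such a system over a totally real or CM field is potentially automorphic if it is irreducible, has distinct Hodge--Tate numbers, and is odd and essentially (conjugate) self-dual. A system with repeated Hodge--Tate numbers cannot come from a cohomological cusp form on $\GL_n$, but it is still expected to appear in completed cohomology \cite{CE}. For $F$ an imaginary CM field we call $r:G_F\to\GL_n(\Qlbar)$ {\em $l$-adically automorphic} if the completed cohomology of $\GL_n/F$, with $l$ inverted, contains a non-zero Hecke eigenvector whose Hecke polynomials are the Frobenius polynomials of $r$ (see section \ref{term}). Our main result is the following.

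\begin{ithm}\label{A}
Let $F$ be a totally real or CM field and let $\{r_\lambda\}$ be any weakly compatible system of representations of $G_F$. There is a set $\mathcal L$ of rational primes of Dirichlet density $1$ with the following property. If $\lambda|l\in\mathcal L$ and $s$ is an irreducible constituent of $r_\lambda$, then there is a finite Galois imaginary CM extension $F'/F$ such that $s|_{G_{F'}}$ is irreducible and $l$-adically automorphic.
\end{ithm}

For example the theorem applies to the cohomology of any smooth projective variety over $F$, and so to the Tate modules of abelian varieties of any dimension. After a twist and an induction it applies over every number field (Corollary \ref{anyfield}).

Since \cite{BLGGT}, irreducibility has been traded for purity \cite{PT}. Self-duality has been removed under restrictions on the weights or on the behaviour at $l$ \cite{ACC,Qi,BCGNT,Ma}, always for distinct Hodge--Tate numbers. Repeated Hodge--Tate numbers have been reached in low rank, notably for abelian surfaces \cite{BCGP}. On the $l$-adic side there are strong results for odd two-dimensional representations (see for instance \cite{Em,Th}), and density theorems for automorphic points in odd polarized deformation spaces \cite{Al,HMS}. The closest earlier work is that of Gee and Newton \cite{GN}. They derive `big $R=\T$' theorems from conjectures on the vanishing and the codimension of completed homology and on local-global compatibility. We assume no conjectures.

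Theorem \ref{A} falls short of classical potential automorphy in all weights, which we have not been able to prove. It gives no information about $L$-functions, and $F'$ depends on $\lambda$ and $s$.

Qian \cite{Qi} has shown that mod $l$ representations are potentially ordinarily automorphic, so what is needed is a lifting theorem. Call $\barr:G_F\to\GL_n(\overline{\mathbb F}_l)$ {\em generic} if there is a prime $q\neq l$, split completely in $F$, such that for all $v|q$ the representation $\barr$ is unramified at $v$ and $\alpha\ne q\beta$ for any two eigenvalues $\alpha,\beta$ (possibly equal) of $\barr(\Frob_v)$. There are then infinitely many such $q$, the field $F$ does not contain $\zeta_l$, and $\barr$ is decomposed generic in the sense of \cite{ACC}.

\begin{ithm}\label{B}
Let $F$ be an imaginary CM field, let $l>n\ge2$, and let $\barr:G_F\to\GL_n(\overline{\mathbb F}_l)$ be continuous and unramified outside a finite set $S$. Assume the following.
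\begin{enumerate}
\item {\bf (Genericity)} $\barr$ is generic.
\item {\bf (Adequacy)} $\barr(G_{F(\zeta_l)})$ is adequate.
\item {\bf (Residual ordinary automorphy)} $\barr$ comes from an $\imath$-ordinary, regular algebraic, cuspidal automorphic representation of $\GL_n(\mathbb A_F)$.
\end{enumerate}
Then there is a soluble CM extension $F'/F$ such that {\em every} continuous lift $r:G_F\to\GL_n(\Qlbar)$ of $\barr$ unramified outside $S$ becomes $l$-adically automorphic over $F'$.
\end{ithm}

This gives a counterpart to Theorem C of \cite{BLGGT} with no self-duality, no parity condition and no $l$-adic Hodge theory.

\begin{ithm}\label{C}
Let $F$ be a totally real or CM field, let $l\ge2(n+1)$, and let $r:G_F\to\GL_n(\Qlbar)$ be continuous. Assume the following.
\begin{enumerate}
\item {\bf (Finite ramification)} Only finitely many places ramify in $r$.
\item {\bf (Genericity)} $\barr$ is generic.
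\item {\bf (Irreducibility)} $\barr|_{G_{F(\zeta_l)}}$ is irreducible.
\end{enumerate}
Then $r$ becomes $l$-adically automorphic over a finite Galois CM extension of $F$, which can be chosen linearly disjoint from any given finite extension.
\end{ithm}

To prove Theorem \ref{B} we patch completed homology, as in \cite{CG,GN}. The patched modules are not finite over the deformation ring, so even a faithful one might have zero fibre at $r$. We bound the dimension of their closed fibre by the dimension $\delta$ of the flag variety, and show that the primes at which the relative dimension is exactly $\delta$ are stable under specialization. The bound comes from symbols of Casimir operators, an idea which Sorgdrager \cite{So} used for Banach representations of $\GL_2$. (For earlier mod $l$ bounds for $\GL_2$ see \cite{BHHMS}.) In higher rank it leads to the global nilpotent cone of Laumon \cite{La}. The infinitesimal characters it needs are those of \cite{DPS,PQ,IM}.

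It remains to see that the patched homology has maximal dimension on each component. Without a vanishing theorem for torsion we only control Euler characteristics, and these might cancel. Moreover $r$ and the automorphic lift may lie on different components away from $l$. We settle both problems at one point of characteristic $l$, where the local representations above $l$ are unipotent and tr\`es ramifi\'ees. Only Steinberg Serre weights survive there. By a form of weight cycling (cf.\ \cite{EGH}) the homology at pro-$l$ Iwahori level is then entirely ordinary, and Hida theory with Taylor's change of level argument \cite{Ta,ACC} shows that its Euler characteristic is non-zero. The use of a well chosen characteristic $l$ point was suggested by \cite{BCGNT}.

Section 1 treats local deformation rings and section 2 modules over Iwasawa algebras. Section 3 bounds the Hecke eigenspaces in completed cohomology. Theorems \ref{B} and \ref{C} are proved in section 4, and Theorem \ref{A} in section 5. The appendix contains two lemmas on nilpotent matrices.

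\subsection*{Notation}
We use the conventions of \cite{BLGGT} for Frobenius elements, Artin maps, Hodge--Tate numbers and adequacy, and write $\epsilon$ for the $l$-adic cyclotomic character. The field $L$ is a sufficiently large finite extension of $\Q_l$, with integers $\CO$, uniformizer $\varpi$ and residue field $k$. The diagonal torus of $\GL_n$ is $T$. A module is {\em supported on} a closed set if a power of the ideal of that set kills it. Until section \ref{pa} we assume $l>n\ge2$.

\section{Local deformation rings.}

\subsection{Recollections.}
Let $F_v$ be a non-archimedean local field of characteristic $0$ with residue field $k(v)$, and let $R_v$ be the universal lifting ring of the trivial representation $G_{F_v}\to\GL_n(k)$.

Suppose that $v\nmid l$ and $\#k(v)\equiv1\bmod l$. For a tuple $\chi=(\chi_1,\dots,\chi_n)$ of characters $\CO_{F_v}^\times\to1+\varpi\CO$, let $R_v^\chi$ be the quotient of $R_v$ over which inertia has characteristic polynomial $\prod(X-\chi_i\circ\Art^{-1})$.

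\begin{lem}[{\cite[Proposition 3.1]{Ta}}]\label{away}
The ring $R^\chi_v/\varpi$ is independent of $\chi$. Every irreducible component of $\Spec R_v^\chi$ has dimension $1+n^2$ and generic point of characteristic $0$. If the $\chi_i$ are distinct there is only one component. Each generic point of $\Spec R_v^1/\varpi$ lies on a unique component of $\Spec R_v^1$.
\end{lem}

Suppose now that $v|l$. Put $d_v=[F_v:\Q_l]$, and let $\mu_v$ be the group of $l$-power roots of unity in $F_v$. Let $R_v^0$ be the quotient of $R_v$ over which $\det\circ\Art$ is trivial on $\mu_v$. For a dominant weight $a=(a_{\tau,i})$ let $R_v^a$ be the crystalline quotient with Hodge--Tate numbers $a_{\tau,i}+n-i$. Let $\Lambda_v\cong\CO[[t_1,\dots,t_{nd_v}]]$ be the quotient of $\CO[[T(\CO_{F_v})]]$ on which the torsion subgroup acts by a given residually trivial character. Let $R_v^{\ord}$ be the quotient of $R_v\widehat\otimes\Lambda_v$ called $R_v^{\det,\ord}$ in \cite{ACC}.

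\begin{lem}\label{atl}
\begin{enumerate}
\item $R_v^0$ is an $\CO$-flat domain of dimension $1+n^2+n^2d_v$.
\item $R_v^a$ is zero, or $\CO$-flat of dimension $1+n^2+d_vn(n-1)/2$.
\item Let $d_v>n(n+1)/2+1$. Then $\Spec R_v^{\ord}$ has one component of dimension $1+n^2+d_vn(n+1)/2$, and the others have dimension smaller by at least $2$. The large component has characteristic $0$. It contains every upper triangular lift whose diagonal on inertia is the one prescribed by $\Lambda_v$.
\end{enumerate}
\end{lem}

See \cite{BIP} for the first part, \cite[\S4.8]{EG} for the second, and \cite[Propositions 6.2.10, 6.2.12]{ACC} for the third. We take $L$ so large that all components are geometrically irreducible. Then a completed tensor product of $\CO$-flat components is irreducible \cite[Lemma 3.3]{BLGHT}.

\subsection{A very ramified point.}
Keep $v|l$ and suppose that $\zeta_l\in F_v$. Write $e$ and $f$ for the ramification index and residue degree of $F_v/\Q_l$. Let $\kappa:G_{F_v}\to\mathbb F_l$ be the Kummer character of a uniformizer $\pi$, let $J$ be the nilpotent Jordan block of size $n$, and put
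\[ \rho_t=\exp(t\kappa J):G_{F_v}\longrightarrow\GL_n(k[[t]]). \]
This defines a prime $\gq_v$ of $R_v$.

Choose one embedding $F_v\to L$ above each embedding $k(v)\to k$. Call $a$ {\em restricted} if $0\le a_{\tau,i}-a_{\tau,i+1}\le l-1$ for the chosen $\tau$, and $a_\tau=0$ for the others. Call it {\em Steinberg} if moreover all these differences are $l-1$.

\begin{lem}\label{elim}
If $a$ is restricted and $\gq_v\in\Spec R_v^a$, then $a$ is Steinberg.
\end{lem}

\begin{proof}
The crystalline lifting rings are the versal rings of a closed substack of the Emerton--Gee stack \cite[\S4.8]{EG}. The representation $\rho_t$ is defined over $k[t]$ and has finite image, so it maps $\mathbb A^1_k$ to this stack. The preimage of the crystalline substack is closed and contains the formal neighbourhood of $0$, so it is all of $\mathbb A^1_k$. Hence $\rho_1$ has a crystalline lift of weight $a$, after enlarging $L$.

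Let $\mathfrak M$ be the reduction modulo $\varpi$ of the Breuil--Kisin module of this lift, formed using $l$-power roots of $\pi$. As $\rho_1$ is self-dual and $\overline\epsilon=1$, the normalization does not matter. Since $\rho_1$ is trivial on the Galois group of $F_v(\pi^{1/l^\infty})$, the module $\mathfrak M$ is a lattice in the trivial \'etale $\varphi$-module $k(v)((u))\otimes_{\mathbb F_l}k^n$. Normalize the valuation of $\mathbb C_l^\flat$ by $\mathrm{val}(u)=1$, and put $e'=e/(l-1)$, an integer. Because the lift is crystalline, the action of $g\in G_{F_v}$ on $\mathbb C_l^\flat\otimes\rho_1$ satisfies
\[ (g-1)\mathfrak M\subset\{\mathrm{val}\ge1+e'\}\otimes\mathfrak M \tag{$*$} \]
(\cite[Corollary 5.10]{GLS}, \cite[Theorem 2.1.12]{Ba}).

Take $g$ in inertia with $\kappa(g)=1$. Then $gu=\varepsilon u$ with $\mathrm{val}(\varepsilon-1)=le'$. If $j\neq0$ is exactly divisible by $l^i$, then $(g-1)u^j$ has valuation $j+l^{i+1}e'$. This integer is also exactly divisible by $l^i$, so it is non-zero and it determines $j$. It follows that $\mathrm{val}((g-1)h)\neq0$ for every Laurent series $h$, and so
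\[ \mathrm{val}(1+(g-1)h)\le0. \]

Decompose $\mathfrak M=\bigoplus\mathfrak M_\sigma$ over the embeddings $\sigma:k(v)\to k$, and filter it by the standard flag of $k^n$. Let $u^{c_{i,\sigma}}e_i$ generate the $i^{th}$ graded piece of $\mathfrak M_\sigma$. Two adjacent pieces form a subquotient which still satisfies $(*)$, with a basis $x=u^ce_i$, $y=u^{c'}(e_{i+1}+he_i)$, where $c=c_{i,\sigma}$ and $c'=c_{i+1,\sigma}$. We have
\[ gy=\varepsilon^{c'}y+\varepsilon^{c'}u^{c'-c}(1+(g-1)h)\,x, \]
so $c'-c\ge1+e'$. The valuations of Frobenius on the $i^{th}$ graded pieces add up to $t_i=(l-1)\sum_\sigma c_{i,\sigma}$. Therefore
\[ t_n-t_1\ge(n-1)f(l-1+e). \]

On the other hand, before reduction the elementary divisors of Frobenius at $u=\tau(\pi)$ are given by the $\tau$-Hodge--Tate numbers. Let $h_\tau^-$ and $h^+_\tau$ be the least and greatest exponents. On each $\sigma$-component Frobenius is divisible by $\prod(u-\tau\pi)^{h_\tau^-}$ and divides $\prod(u-\tau\pi)^{h_\tau^+}$, the products being over the $\tau$ belonging to that component. So every $t_i$ lies between $\sum_\tau h^-_\tau$ and $\sum_\tau h^+_\tau$, and
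\[ t_n-t_1\le(n-1)ef+\textstyle\sum_\tau(a_{\tau,1}-a_{\tau,n}). \]
Thus $\sum_\tau(a_{\tau,1}-a_{\tau,n})\ge(n-1)f(l-1)$, which forces $a$ to be Steinberg.
\end{proof}

\section{Modules over Iwasawa algebras.}

In this section $K=\prod_v\exp(l^2M_m(\CO_{F_v}))$ for finitely many $l$-adic fields $F_v$, and $h=\dim K$. The ring $P=\CO[[z_1,\dots,z_s]]$ has maximal ideal $\gm_P$. All modules are finitely generated.

\subsection{Dimension.}
Let $R$ be a complete noetherian local ring with finite residue field of characteristic $l$. The dimension of an $R[[K]]$-module $M$ is the Krull dimension of its graded module for the maximal ideal. We use the following standard facts (\cite{LvO}, \cite[Appendix A]{GN}, \cite[\S2]{EP}). If $R$ is regular then $R[[K]]$ is Auslander regular, and
\[ \dim M=\dim R+h-\min\{j:\Ext^j_{R[[K]]}(M,R[[K]])\ne0\}. \]
These $\Ext$ modules have dimension at most $\dim M$. The dimension can be computed from any complete filtration with regular commutative graded ring. If $R=k$, it is the exponent $c$ for which the coinvariants of $K^{l^i}$ have $k$-dimension of order $l^{ci}$.

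For an ideal $\gp$ of $R$ put $d_\gp(M)=\dim M/\gp M$. For a bounded complex, $d_\gp$ is the maximum over its homology modules.

\begin{lem}\label{serre}
\begin{enumerate}
\item If $M'\subset M$ then $d_\gp(M)=\max(d_\gp(M'),d_\gp(M/M'))$.
\item Tensoring a complex with the Koszul complex on elements of $\gp$ does not change $d_\gp$.
\end{enumerate}
\end{lem}

\begin{proof}
The Artin--Rees lemma holds for centrally generated ideals. So $M'/\gp M'$ is a subquotient of some $M/\gp^iM$, which has dimension $d_\gp(M)$. This gives the first part. For the second, if $C'$ is the cone of $y\in\gp$ on $C$, then $H_j(C')$ is an extension of $H_{j-1}(C)[y]$ by $H_j(C)/y$.
\end{proof}

\subsection{Specialization.}

\begin{prop}\label{spec}
Let $M$ be a $P[[K]]$-module with $d_{\gm_P}(M)\le\delta$. Then $d_\gp(M)\le\dim P/\gp+\delta$ for all primes $\gp$ of $P$. Call $\gp$ {\em full} if equality holds. Any prime containing a full prime is full.
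\end{prop}

\begin{proof}
Put $c=h-\delta$. Let $R$ be a quotient of $P$, let $M'$ be an $R[[K]]$-module with $d_{\gm_P}(M')\le\delta$, and let $N$ be an $R$-module. We claim that
\[ \Ext^j_{R[[K]]}(M',N[[K]])=0\quad\text{for } j<c. \tag{$\dagger$} \]
The modules $\Tor^R_i(M',k)$ have dimension at most $\delta$ by Lemma \ref{serre}. So for $N=k$ the claim follows from the spectral sequence with terms $\Ext^j_{k[[K]]}(\Tor_i^R(M',k),k[[K]])$. It follows for $N$ of finite length by d\'evissage, and in general because inverse limits of compact modules are exact.

Hence $\Phi(N)=\Ext^c_{P[[K]]}(M,N[[K]])$ is a left exact functor of $N$. Take $R=P/\gp$, choose a regular subring $R_0$ over which $R$ is finite, and put $\omega=\Hom_{R_0}(R,R_0)$. Consider the change of rings spectral sequences
\begin{align*}
\Ext^j_{R[[K]]}(\Tor^P_i(M,R),\omega[[K]])&\Rightarrow\Ext^{i+j}_{P[[K]]}(M,\omega[[K]]),\\
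\Ext^j_{R[[K]]}(M/\gp M,\Ext^i_{R_0}(R,R_0)[[K]])&\Rightarrow\Ext^{i+j}_{R_0[[K]]}(M/\gp M,R_0[[K]]).
\end{align*}
By $(\dagger)$ the last group vanishes in degrees less than $c$, and in degree $c$ it is $\Phi(\omega)$. This proves the inequality, and shows that $\gp$ is full exactly when $\Phi(\omega)\ne0$. Each non-zero torsion free $R$-module embeds in a finite sum of copies of any other, so here $\omega$ may be replaced by any of them.

Suppose that $\gq\subset\gp$ and that $\gp$ is not full. Let $\gp^{(i)}$ be the symbolic powers of $\gp$ in the domain $R'=P/\gq$. The quotients $\gp^{(i)}/\gp^{(i+1)}$ are torsion free over $P/\gp$, so $\Phi(R'/\gp^{(i)})=0$ for all $i$. As $R'$ is compact and $\bigcap\gp^{(i)}=0$, we have $R'[[K]]=\varprojlim(R'/\gp^{(i)})[[K]]$. Thus $\Phi(R')=0$, and $\gq$ is not full.
\end{proof}

\subsection{Euler characteristics.}

\begin{prop}\label{euler}
Let $C$ be a bounded complex of compact projective $\CO[[K]]$-modules on which $P$ acts continuously up to homotopy, with homology finitely generated over $P[[K]]$. Let $\eta$ be a prime of $P$ such that $H_*(k\otimes_{\CO[[K]]}C)_\eta$ has finite length and non-zero Euler characteristic. Then for some $j$ the image of $H_j(C)$ in $H_j(C)_\eta$ has dimension at least $\dim P/\eta+h+1$.
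\end{prop}

\begin{proof}
Filter by powers of the maximal ideal $\gn$ of $\CO[[K]]$. For a $P[[K]]$-module $N$, the module $\gr N$ is finite over $(P/\varpi)[\xi_0,\dots,\xi_h]$, is generated in degree $0$, and has dimension $\dim N$. Lifting the Koszul resolution of $k$ gives a $P$-linear spectral sequence from the Koszul homology $H_*(\xi;\gr N)$ to $\Tor_*^{\CO[[K]]}(k,N)$. So these $\Tor$ groups are finite $P$-modules, supported on the support of $N/\gn N$.

Suppose that $(N/\gn N)_\eta$ has finite length. The Euler characteristic $\chi(N)$ of the $\Tor$ groups at $\eta$ is then that of the Koszul homology. By Serre's theorem it vanishes unless $(\gr N)_\eta$ has dimension $h+1$. So $\chi(N)\ne0$ implies $\dim N\ge\dim P/\eta+h+1$.

Now use the spectral sequence $\Tor_i(k,H_j(C))\Rightarrow H_{i+j}(k\otimes C)$. If $\eta'\subsetneq\eta$ and $j$ were minimal with $(H_j(C)/\gn)_{\eta'}\ne0$, then $H_j(k\otimes C)_{\eta'}$ would be non-zero. Hence all the $\chi(H_j(C))$ are defined. Their alternating sum is non-zero, so one of them is non-zero. Finally the kernel of $H_j(C)\to H_j(C)_\eta$ is killed by a single element outside $\eta$, so it does not contribute to $\chi$.
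\end{proof}

\subsection{Infinitesimal characters.}
Let $\CD$ be the algebra of $L$-valued locally analytic distributions on $K$. It is a domain, flat over $\CO[[K]]$ \cite{ST}. It contains the centre $\mathcal Z$ of the enveloping algebra of $\operatorname{Lie}K\otimes L=\bigoplus_{v,\tau}\mathfrak{gl}_m(L)$. Let $P^{\rm an}$ be the ring of power series in the $z_i$ which converge on the open unit polydisc. Let $M$ be a $P[[K]]$-module which is finite over $\CO[[K]]$. A power of $\gm_P$ takes $M$ into $\gn M$, so $P^{\rm an}$ acts on $\CD\otimes_{\CO[[K]]}M$ by continuity.

\begin{thm}\label{gk}
Suppose that $M$ is $\CO$-flat and that each element of $\mathcal Z$ acts on $\CD\otimes M$ as an element of $P^{\rm an}$. Then
\[ d_{\gm_P}(M)\le\textstyle\sum_v[F_v:\Q_l]\,m(m-1)/2. \]
\end{thm}

\begin{proof}
{\em Step 1: valuations.} For each $v$, with invariants $e$ and $f$, choose a uniformizer $\pi$, a generator $\mathfrak d$ of the different, and a $\Z_l$-basis $y_1,\dots,y_f$ of $W(k(v))$. Let $x_{ji}$, for $0\le j<e$, be the basis of $\CO_{F_v}$ which is trace dual to the $\pi^jy_i/\mathfrak d$. The elements $g=\exp(l^2x_{ji}E)$, with $E$ a matrix unit, form an ordered basis of $K$. The ring $A=P[[K]]$ consists of the power series in the $z$'s and the elements $b=g-1$. Give $b$ the weight $\omega(b)=l^{-j/e}\in(1/l,1]$.

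For $\varepsilon>0$ and $0<t<1/2$, filter $A$ by the function $w$ with $w(l)=1$, $w(z_i)=\varepsilon$ and $w(b)=t\omega(b)$. As $[K,K]\subset K^{l^2}$, the commutator of two of the $b$'s has weight at least $\min(1,lt)>2t$. So monomials can be reordered modulo terms of higher weight, and $w$ is a valuation with graded ring the polynomial ring $k[\varpi,z,\xi]$. Here $\xi$ denotes the symbols of the $b$'s. Both $\CD$ and $P^{\rm an}$ map continuously to the completion $A_w$ of $A[1/l]$.

{\em Step 2: the graded module does not depend on $t$.} Write $M=A^a/N$, and let $\overline N$ be the image of $N$ in $(A/\varpi)^a$. Order monomials first by their degree in $z$ and then by their weight in $b$. The lowest order parts of the elements of $\overline N$ span a submodule $N_0$ of $k[z,\xi]^a$. Let $Q$ be the quotient, and let $\mathcal B$ be a set of monomials forming a basis of $Q$. Then $Q/zQ$ is a graded module of $M/\gm_PM$, so it is enough to bound its dimension.

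Choose finitely many $f_i\in N$ such that the lowest order parts of their reductions generate $N_0$. Fix $\varepsilon$ sufficiently small. For all sufficiently small $t$, these lowest order parts are the $w$-symbols of the $f_i$. By successive approximation any $f\in N$ can be written $\sum a_if_i+f'$, where $w(a_if_i)\ge w(f)$ and $f'$ is an infinite $\CO$-linear combination of $\mathcal B$. Suppose $f'\neq0$. As $M$ is $\CO$-flat, dividing $f'$ by a power of $\varpi$ and reducing gives a non-zero element of $\overline N$ involving only monomials in $\mathcal B$. This is impossible. So $f'=0$, and $\gr_wN=N_0[\varpi]$.

{\em Step 3: symbols of Casimir operators.} Fix $v$ and $\tau$. Let $X$ be the $m\times m$ matrix whose entries are the matrix units of the corresponding factor $\mathfrak{gl}_m(L)$. Let $b_{ji}$ and $\xi_{ji}$ be the matrices formed from the $b$'s attached to $x_{ji}$ and from their symbols. Logarithms and powers of these matrices are taken entry by entry. By the choice of the $x_{ji}$, up to a constant factor
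\[ X=\textstyle\sum_{j,i}\tau(\pi^jy_i)\log(1+b_{ji}). \]
Only the terms $b^{l^c}/l^c$ of a logarithm can have least weight. For $u=c-j/e\in\frac1e\Z$, the terms with indices $(j,c)$ have weight $tl^u-u$. Together they have symbol $\alpha_uY_u$, where
\[ Y_u=\textstyle\sum_i\overline{\tau(y_i)}\,\xi_{ji}^{\,l^c} \]
and $\alpha_u$ is a monomial in $\varpi$ of weight $-u$.

Given a large $u$, define $t$ by $tl^u(l^{1/e}-1)=1/e$. By convexity the least weight is attained exactly at $u$ and $u'=u+1/e$. So $X$ has symbol $\alpha_uY_u+\alpha_{u'}Y_{u'}$, up to a unit. As $u\to\infty$ we have $t\to0$ and $w(X)\to-\infty$.

Let $c_i$ be the degree $i$ coefficient of the characteristic polynomial. There is $Z_i\in\mathcal Z$ equal to $c_i(X)$ plus terms of lower degree. Say it acts as $s_i\in P^{\rm an}$. The natural map from $\CD\otimes M$ to the $w$-completion of $M[1/l]$ is continuous, so $Z_i-s_i$ takes the basis of $A^a$ into the closure of $N[1/l]$. The weight $w(s_i)$ does not depend on $t$. So for $u$ large the symbol of $Z_i-s_i$ is a unit times $c_i(\alpha_uY_u+\alpha_{u'}Y_{u'})$, and by step 2 this kills $Q[\varpi^{\pm1}]$. The ratio $\alpha_u/\alpha_{u'}$ is a non-constant function of $\varpi$. Hence, at every $\overline k$-point of the support of $Q$, all linear combinations of $Y_u$ and $Y_{u+1/e}$ are nilpotent.

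{\em Step 4.} The matrix $Y_{u+f}$ is obtained from $Y_u$ by raising its entries to the power $l^f$. Moreover $ef$ consecutive matrices $Y_u$ determine all the $\xi_{ji}$, because the $\overline y_i$ are a basis of $k(v)$. By Lemma \ref{chain}, the coordinates $\xi$ attached to $v$ lie in a variety of dimension at most $ef\,m(m-1)/2$. Summing over $v$ bounds $\dim Q/zQ$ as required.
\end{proof}

\section{Completed cohomology.}

\subsection{Terminology.}\label{term}
Let $F$ be an imaginary CM field of degree $d$. Put
\[ \delta=dn(n-1)/2,\qquad b=dn(n+1)/2,\qquad l_0=dn/2-1. \]
Let $K_0=\GL_n(\CO_{F,l})$, and let $K\subset K_0$ be as in section 2. It has dimension $b+\delta$. For a neat level $U$ let $X_U$ be the locally symmetric space of $\GL_n/F$, as in \cite{ACC}. For a tame level $U^l$ put
\[ \widetilde H^j(U^l)=\varprojlim_i\varinjlim_{U_l}H^j(X_{U^lU_l},\CO/\varpi^i). \]
We call $r$ {\em $l$-adically automorphic} if, for some $L$, $U^l$ and $j$, there is a non-zero vector in $\widetilde H^j(U^l)[1/l]$ on which the Hecke polynomial at $v$ acts as $\det(X-r(\Frob_v))$ for almost all $v$.

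If $U^lK_0$ is neat there is a bounded complex $C(U^l)$ of finite projective $\CO[[K_0]]$-modules, with a Hecke action up to homotopy, which computes completed homology. The space $\widetilde H^j(U^l)[1/l]$ is the continuous $L$-dual of $H_j(C(U^l))$. (See \cite{CE}, \cite[\S2]{GN}.) For a dominant weight $a$, let $V_a$ be the lattice for which $V_a\otimes_{\CO[[K_0]]}C(U^l)$ is dual to the cohomology of weight $a$ and level $U^lK_0$.

Let $S$ be a finite set of places, stable under complex conjugation and containing those above $l$, outside which $U$ is maximal. Consider the following conditions.
\begin{enumerate}
\item[(H1)] Each rational prime which lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$.
\item[(H2)] Each place of $F^+$ above $l$ has local degree at most $[F^+:\Q]/4$.
\end{enumerate}
Assume them, and let $\gm$ be a maximal ideal of the Hecke algebra away from $S$ whose Galois representation $\barr$ is absolutely irreducible and generic. The Hecke algebra acting on the $\gm$-part of the cohomology of $X_U$, with integral or torsion coefficients of any weight $a$, carries a lift $\rho$ of $\barr$ modulo an ideal whose exponent of nilpotence is bounded in terms of $n$ and $d$ \cite[Theorem 2.3.7]{ACC}. The ideal can be chosen so that the following hold.
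\begin{enumerate}
\item[(G1)] If $v\nmid l$ and $U_v$ lies between the pro-$v$ Iwahori and the Iwahori subgroup, then the characteristic polynomials of inertia at $v$ are given by the diamond operators \cite[Theorem 3.1.1]{ACC}.
\item[(G2)] If $U_l=K_0$, then at each $v|l$ the lift $\rho$ factors through the crystalline lifting ring of weight $a$ \cite[Theorem 4.2.15]{CN}.
\item[(G3)] On the ordinary part, at each $v|l$ the lift $\rho$ satisfies the conditions defining $R^{\ord}_v$, with diagonal characters given by the diamond and $U_v$ operators \cite[Theorem 5.5.1]{ACC}.
\end{enumerate}
We also need a fact in characteristic $0$.
\begin{enumerate}
\item[(G4)] The $\gm$-part of the rational cohomology lies in $l_0+1$ consecutive degrees. Every regular algebraic cuspidal representation of the given weight and level which lifts $\barr$ contributes to it \cite[Theorem 2.4.10]{ACC}.
\end{enumerate}

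\subsection{The size of Hecke eigenspaces.}

\begin{prop}\label{fibre}
Under these assumptions $\dim H_j(C(U^l))/\gm\le\delta$ for all $j$.
\end{prop}

\begin{proof}
We pass to the quasi-split unitary group $U(n,n)$, following \cite{IM}. Lemma \ref{serre} applies to Hecke ideals, because on a noetherian module they may be replaced by finitely generated subideals. We may enlarge $S$, twist $\barr$ by a character, and (by the Hochschild--Serre spectral sequence) shrink $U^l$. After a twist, as in the proof of \cite[Corollary 4.4.8]{ACC}, the representation $\barr\oplus\barr^{c,\vee}\overline\epsilon^{1-2n}$ is decomposed generic. Let $\widetilde\gm$ be the corresponding maximal ideal for $U(n,n)$, whose group of $l$-adic points is a product of groups $\GL_{2n}(F_v)$. Let $\widetilde K$ be its subgroup as in section 2, and put $\Omega=\CO[[\widetilde K]]$. Put $d'=dn^2/2$, the complex dimension of the Shimura variety.

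Write $H_i$, $H_i^{BM}$ and $H_i^\partial$ for its completed homology, Borel--Moore homology and boundary homology, localized at $\widetilde\gm$. By \cite[Theorem 1.1]{CS} we have $H_i=0$ for $i<d'$ and $H_i^{BM}=0$ for $i>d'$. Only the Siegel stratum contributes to the boundary \cite[Theorem 2.4.2]{ACC}. It is a union of torus bundles over spaces of dimension $d'-1$, and the tori become acyclic in the limit. So $H_i^\partial=0$ for $i\ge d'$. It follows that $H=H_{d'}$ is the only non-zero $H_i$, and that it embeds in $H_{d'}^{BM}$. Let $H'$ be the analogous module for the dual maximal ideal. Poincar\'e duality gives
\[ H^{BM}_{d'-i}=\Ext^i_\Omega(H',\Omega). \]
In particular $H$ embeds in a finite free $\Omega$-module.

Next we check that Theorem \ref{gk} applies to $H$. (This is the argument of \cite{DPS} and \cite[\S3]{IM}.) Let $V$ run over the irreducible algebraic representations whose highest weight avoids a suitable finite union of hyperplanes. Then $V\otimes_\Omega H$ is dual to a space of cusp forms. It is a semi-simple Hecke module, and its Galois representations have the Hodge--Tate numbers given by the infinitesimal character of $V$ \cite[Theorems 2.4.11, 2.3.3]{ACC}. No non-zero $x\in\CD$ kills all these $V$. Indeed some non-zero $Z\in\mathcal Z$ kills the excluded ones, so $Zx$ would vanish on the algebraic functions, which are dense in the locally analytic ones. By flatness $\CD\otimes H$ embeds in a free $\CD$-module, and hence in $\prod_V\operatorname{End}(V)\otimes_\Omega H$.

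The completed Hecke algebra of $H$ therefore carries a Galois determinant. So it is a quotient of a pseudo-deformation ring, and thus of some $P$. The coefficients of the Sen polynomials are analytic functions on its generic fibre \cite{PQ}. So each element of $\mathcal Z$ agrees with some element of $P^{\rm an}$ on every $\operatorname{End}(V)\otimes H$, and hence on $\CD\otimes H$. Theorem \ref{gk} gives
\[ d_{\widetilde\gm}(H)\le(d/2)\,n(2n-1)=\delta+d', \]
and likewise for $H'$.

Koszul complexes commute with $R\Hom_\Omega(-,\Omega)$ up to a shift. So Lemma \ref{serre} gives the same bound for all the $H_i^{BM}$, and then for the $H_i^\partial$. By \cite[Theorem 5.4.1]{ACC}, the mod $\varpi$ completed cohomology of the boundary contains the parabolic induction of that of $\GL_n$, Hecke equivariantly. Counting invariants of congruence subgroups shows that this induction adds at least $d'$, the dimension of the unipotent radical, to the dimension of the dual. So the $\gm$-eigenspaces for $\GL_n$ have duals of dimension at most $\delta$. One more use of Lemma \ref{serre} finishes the proof.
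\end{proof}

\section{The main theorems.}

\subsection{Patching.}\label{patching}
Let $\barr$ be as in Theorem \ref{B}, and let $\pi$ be the automorphic representation. In this subsection and the next we assume (H1) and (H2) for a set $S=S_l\sqcup S_r\sqcup S_a$, where $S_l$ is the set of places above $l$. We also assume the following.
\begin{enumerate}
\item[(H3)] For $v\in S_l\cup S_r$ the restriction $\barr|_{G_{F_v}}$ is trivial, $\zeta_l\in F_v$, and $\pi_v$ has an Iwahori fixed vector. Elsewhere $\pi$ is unramified. For $v|l$ we have $d_v>n(n+1)/2+1$.
\item[(H4)] $S_a$ consists of the places above two odd primes $q$ as in the definition of genericity.
\end{enumerate}
For $v\in S_a$ we have $H^2(G_{F_v},\operatorname{ad}\barr)=0$, so the lifting ring $R_v$ is formally smooth of dimension $1+n^2$.

Let $U^l$ be the Iwahori subgroup at $S_r$, the pro-$v$ Iwahori subgroup at $S_a$, and maximal elsewhere. Then $U^lK_0$ is neat \cite[Lemma 6.5.2]{ACC}. Let $\Delta$ be the maximal $l$-power quotient of $\prod_{v\in S_r}T(k(v))$, and let $U_1^l$ be the kernel of $U^l\to\Delta$. Put $C=C(U_1^l)_\gm$, a perfect complex over $\CO[[K_0\times\Delta]]$, and let $\T$ be the closure of the Hecke algebra in its endomorphism ring. Let $R^{\univ}$ be the universal deformation ring of $\barr$ unramified outside $S$. There is a surjection $R^{\univ}\to\T/\gJ$ with $\gJ$ nilpotent.

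Let $I_1\subset K_0$ be the pro-$l$ Iwahori subgroup, and let $\mu=\prod_{v|l}\mu_v$, a central subgroup of $I_1$. Let $\Lambda=\widehat\bigotimes_{v|l}\Lambda_v$, where the torsion acts through the weight of $\pi$. Note that by (G3) and (H3) the groups $T(k(v))$, for $v|l$, act trivially on the ordinary part of completed homology.

For an integer $g$ put $R_\infty=(\widehat\bigotimes_{v\in S}R_v)[[x_1,\dots,x_g]]$. We define closed subsets of $\Spec R_\infty$ and $\Spec R_\infty\widehat\otimes\Lambda$ by local conditions.
\begin{itemize}
\item $\CX$ is cut out by the $R_v^0$ at $S_l$ and the $R_v^1$ at $S_r$.
\item $\CX^a$ is cut out by the $R_v^a$ at $S_l$ and the $R^1_v$ at $S_r$.
\item For a character $\chi$ of $\Delta$, the set $\CY^\chi$ is cut out by the $R_v^{\ord}$ at $S_l$ and the $R_v^\chi$ at $S_r$.
\end{itemize}
Put $D=1+n^2\#S+\delta+g$. By Lemmas \ref{away} and \ref{atl}, the set $\CX$ is equidimensional of dimension $D+b$, the special fibre of $\CX^a$ has dimension at most $D-1$, and $\dim\CY^\chi=D+nd$.

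\begin{prop}\label{patch}
For a suitable $g$ there exist
\begin{itemize}
\item a power series ring $S_\infty$ over $\CO$ of dimension $D+l_0$, with augmentation ideal $\ga$;
\item a power series ring $P$ over $S_\infty$, and a surjection $P\to R_\infty$;
\item a bounded complex $C_\infty$ of finite projective $S_\infty[[K_0\times\Delta]]$-modules, and perfect complexes $B^\chi$ over $S_\infty\widehat\otimes\Lambda$, on which $P$ acts up to homotopy.
\end{itemize}
They have the following properties, where for a representation $\sigma$ of $K_0$ we write $H_*(\sigma)$ for the homology of $\sigma\otimes_{\CO[[K_0\times\Delta]]}C_\infty$.
\begin{enumerate}
\item $C_\infty/\ga\cong C$, and $P$ acts on it through $\T$. The map $P\to\T/\gJ$ factors through a surjection $R_\infty/\ga\to R^{\univ}$ of algebras over the $R_v$.
\item $H_*(\CO[[K_0/\mu]])$ is supported on $\CX$, and $H_*(V_a)$ on $\CX^a$, and $H_*(B^\chi)$ on $\CY^\chi$.
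\item The complex $\overline B=B^\chi/\varpi$ does not depend on $\chi$. Modulo $\ga$ and at the weight of $\pi$, the complex $B^1$ is dual to the $\gm$-part of the ordinary cohomology of that weight and Iwahori level.
\item The pro-$l$ Iwahori--Hecke algebra acts $P$-linearly on $H=H_*(k[K_0/I_1])$. The ordinary part of $H$ is $H_*(\overline B\otimes_\Lambda k)$. On its complement the operator $U_l$ is topologically nilpotent.
\end{enumerate}
\end{prop}

\begin{proof}
This is the usual construction, made at infinite level as in \cite[\S3]{GN}. By \cite{MT} (and \cite[\S6]{ACC} when the image is enormous) there are an integer $q$ and Taylor--Wiles data $Q_i$ with the following properties. The group $\Delta_i$ of diamond operators is a quotient of $\Z_l^q$ which surjects onto $(\Z/l^i)^q$. The $S$-framed deformation ring $R_i$, with no condition at $S$, is a quotient of $R_\infty$ for $g=q-n^2d/2$. The analogue $C_i$ of $C$ at the auxiliary level satisfies $C_i\otimes_{\CO[\Delta_i]}\CO\cong C$. This last assertion involves only Hecke operators at $Q_i$, so the level at $l$ plays no role in it.

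Let $S_\infty$ be $\CO[[\Z_l^q]]$ with $n^2\#S-1$ framing variables adjoined. It has dimension $D+l_0$. Adjoin the framing variables to $C_i$ and to its completed Hecke algebra $\T_i$. The elements of $\T_i$ which vanish on homology at every finite level form an ideal with bounded exponent of nilpotence. So $R_i$ maps $S_\infty$-linearly onto a quotient of $\T_i$ by an ideal with bounded exponent of nilpotence. Choose topological generators $z_1,\dots,z_s$ of $R_\infty$ and put $P=S_\infty[[z_1,\dots,z_s]]$. Lift the images of the $z_j$ to $\T_i$, and lift $S_\infty\to R_i$ to $R_\infty$. This gives an action of $P$ on $C_i$, and a surjection $P\to R_\infty$ whose kernel acts nilpotently with bounded exponent.

Take the $C_i$ minimal, so that their ranks do not depend on $i$. Modulo each open ideal pass to the limit along a fixed non-principal ultrafilter, and then take the inverse limit. Do the same with the Hida complexes of \cite[\S\S5.2, 6.6]{ACC}, twisted by $\chi$, and with the Hecke operators at $l$. The Hida complexes are summands of coinvariants of the $C_i$, so $P$ acts on everything compatibly. Properties (1), (3) and (4) hold for each $i$ and pass to the limit.

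By (G1)--(G3) and the Hochschild--Serre spectral sequence, the ideals in (2) act nilpotently at each finite level, with bounded exponent. So they act nilpotently in the limit. Only the condition on determinants needs comment. Comparing Frobenius elements shows that $(\epsilon^{n(n-1)/2}\det\rho)\circ\Art$ gives the action of the centre. This is trivial on $\mu$ when the level contains $\mu$, and $\epsilon\circ\Art$ is trivial on $\mu$ because $l$ is odd.
\end{proof}

\subsection{A preliminary lifting result.}
Let $R$ be the quotient of $R^{\univ}$ cut out by the $R_v^0$ at $S_l$ and the $R_v^1$ at $S_r$.

\begin{thm}\label{prelim}
Every prime $\gp$ of $R$ comes from a prime of $\T$, and
\[ \max_j\,\dim H_j(C)/\gp H_j(C)=\dim R/\gp+\delta. \]
In particular every $\Qlbar$-point of $R$ is $l$-adically automorphic.
\end{thm}

\begin{proof}
{\em Step 1: closed fibres.} Dividing by the nilpotent ideal $\gJ$ does not change the dimension of a module. So Proposition \ref{fibre} gives $d_{\gm_P}(C)\le\delta$. By Lemma \ref{serre}, applied to generators of $\ga$, we get $d_{\gm_P}(C_\infty)\le\delta$.

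{\em Step 2: the ordinary cycle.} We follow \cite[\S6.3]{ACC}. Put $D'=D+nd$. Let $Z(B^\chi)$ be the alternating sum of the $D'$-dimensional cycles of the $H_j(B^\chi)$. Define $Z(\overline B)$ in the same way in dimension $D'-1$. All $D'$-dimensional components of $\CY^\chi$ have characteristic $0$, so $Z(\overline B)$ is the intersection of $Z(B^\chi)$ with $\varpi=0$, for every $\chi$.

Localize $B^1$ at the prime of $S_\infty\widehat\otimes\Lambda$ given by $\ga$ and the weight of $\pi$. By (G4) we obtain a non-zero perfect complex over a regular local ring, lying in $l_0+1$ consecutive degrees. Its homology has codimension at least $l_0$. By \cite[Lemma 6.2]{CG} the homology lies in one degree and has codimension exactly $l_0$. So $Z(B^1)\ne0$. By Lemmas \ref{away} and \ref{atl}, the special fibres of distinct $D'$-dimensional components of $\CY^1$ have no component in common. So $Z(\overline B)\ne0$.

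As $l>n$, we may choose $\chi$ with distinct entries at each place of $S_r$. Then $\CY^\chi$ has a unique component $\CY$ of dimension $D'$. We conclude that
\[ Z(\overline B)=m\,[\CY/\varpi]\quad\text{for some integer } m\neq0. \]

{\em Step 3: localization at a very ramified point.} Let $\gP\subset P$ be a generic point of $\CX$. It determines a component of $\Spec R_v^1$ for each $v\in S_r$. Let $\gq_v$ be a generic point of the special fibre of that component. For $v|l$ let $\gq_v$ be as in Lemma \ref{elim}. Choose a prime $\gq$ of $R_\infty$ lying over all these $\gq_v$. Then $\gq$ lies on the component $\gP$ of $\CX$ and on no other. As $\rho_t$ is upper triangular and unipotent, $(\gq,\gm_\Lambda)$ lies on $\CY$.

The irreducible $k$-representations $F_a$ of $K_0$ are indexed by restricted weights. Put $|a|=\sum_\tau\sum_{i<j}(a_{\tau,i}-a_{\tau,j})$. By highest weight theory and Steinberg's tensor product theorem, $V_a/\varpi$ contains $F_a$ once, and its other constituents $F_{a'}$ have $|a'|<|a|$. Induction on $|a|$, using Proposition \ref{patch}(2) and Lemma \ref{elim}, now shows two things.
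\begin{itemize}
\item Every $H_*(F_a)$, and hence $H$, has support of dimension at most $D-1$.
\item $H_*(F_a)_\gq=0$ unless $a$ is Steinberg at every $v|l$.
\end{itemize}

We claim that $H_\gq$ is ordinary. Let $H^\flat$ be the image of $H$ in $H_\gq$. For a finite simple reflection $s$, the Hecke operator $T_s$ is induced by an endomorphism of $k[K_0/I_1]$. The Steinberg constituents form a direct summand of $k[K_0/I_1]$, on which this endomorphism is bijective. So $T_s$ is injective on $H^\flat$. It satisfies a polynomial over $k$, so it is bijective on $H^\flat$. The double cosets of length zero are invertible. For $\GL_n$ every double coset is a product of these and the $T_s$, because the affine simple reflection is conjugate to a finite one by an element of length zero. So $U_l$ is bijective on $H^\flat$. By Nakayama's lemma the non-ordinary part of $H^\flat$ is zero, which proves the claim.

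{\em Step 4: an Euler characteristic.} Let $\eta\subset\gq$ be a generic point of $\CY\cap V(\gm_\Lambda)$, viewed as a prime of $P$. Write $\gm_\Lambda=(\varpi,t_1,\dots,t_{nd})$. By Krull's theorem $\dim P/\eta\ge D-1$. Since $m\neq0$, the prime $\eta$ lies in the support of $H_*(\overline B\otimes_\Lambda k)$. So by step 3 we have $\dim P/\eta=D-1$, and
\[ H_\eta=H_*(\overline B\otimes_\Lambda k)_\eta \]
has finite length. By Serre's formula for Koszul homology and the associativity formula for multiplicities, its Euler characteristic is
\[ \textstyle\sum_j(-1)^je(t_1,\dots,t_{nd};H_j(\overline B)_\eta)=m\,e(t_1,\dots,t_{nd};\CO_{\CY/\varpi,\eta}). \]
This is non-zero.

{\em Step 5: all points of $\CX$ are full.} Put $C'=\CO\otimes_{\CO[\mu\times\Delta]}C_\infty$. The homology of $k\otimes_{\CO[[K]]}C'$ is $H_*(k[K_0/K\mu])$. As $I_1$ is a pro-$l$ group, $k[K_0/K\mu]$ is a successive extension of copies of $k[K_0/I_1]$. So by step 4, Proposition \ref{euler} applies to $C'$ and $\eta$. For some $j$ the image $N$ of $H_j(C')$ in $H_j(C')_\eta$ satisfies
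\[ \dim N\ge(D-1)+(b+\delta)+1=\dim P/\gP+\delta. \]
Now $H_j(C')$ is supported on $\CX$, and $\gP$ is the only component of $\CX$ through $\eta$. So a power of $\gP$ kills $N$, and $d_\gP(C')\ge\dim P/\gP+\delta$. The Hochschild--Serre spectral sequence for $\mu\times\Delta$ and Lemma \ref{serre} give $d_\gP(C_\infty)\ge d_\gP(C')$. Thus $\gP$ is full for one of the homology modules of $C_\infty$. Since $\gP$ was arbitrary, Proposition \ref{spec} shows that
\[ d_\gp(C_\infty)=\dim P/\gp+\delta\quad\text{for all }\gp\in\CX. \]

{\em Step 6: descent to $C$.} A prime of $R$ pulls back to a prime $\gp\in\CX$ containing $\ga$. By Lemma \ref{serre} we have $d_\gp(C)=\dim P/\gp+\delta$. The kernel of $P\to\T/\gJ$ acts nilpotently on $H_*(C)$. If it were not contained in $\gp$, the inequality of Proposition \ref{spec} would make $d_\gp(C)$ smaller. This proves the first assertion.

For a $\Qlbar$-point, some $H_j(C)/\gp H_j(C)$ has dimension $\delta+1$. Its reduction modulo $\varpi$ has dimension at most $\delta$, so it is not killed by a power of $l$. Its continuous $L$-dual is therefore a non-zero subspace of $\widetilde H^j(U_1^l)[1/l]$ killed by $\gp$. After enlarging $L$ this contains the required eigenvector.
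\end{proof}

We remark that $\CX\cap V(\ga)$ has dimension at least $1+b-l_0$. So the proof also shows that $H_*(C)$ has codimension at most $l_0$ over $\CO[[K]]$, one of the inequalities predicted in \cite{CE}.

\subsection{Automorphy lifting: the general case.}

\begin{proof}[Proof of Theorem \ref{B}]
We reduce to Theorem \ref{prelim}, as in the proof of \cite[Theorem 6.1.1]{ACC}. Let $\Sigma$ be a finite set of rational primes containing $l$, the primes below $S$, and those at which $F$ or $\pi$ ramifies. Let $F_1/\Q$ be any finite Galois extension containing $\overline F^{\ker\barr}(\zeta_l)$. Choose a finite set $W$ of primes outside $\Sigma$, containing a prime $q$ as in the definition of genericity. Take $W$ so large that a Galois extension of $\Q$ in which $W$ splits completely is linearly disjoint from $F_1$. All the fields below are chosen with $W$ completely split.

By \cite[Lemmas A.2.1, A.2.2]{BLGGT} there is a soluble totally real Galois extension $E_0/\Q$ with arbitrarily large completions at $\Sigma$, containing a quartic field in which $l$ splits completely. So over any CM field containing $FE_0$ we may assume (H2) and the local conditions in (H3). We may also assume the following for all lifts $r$ of $\barr$ at once.
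\begin{itemize}
\item Above $\Sigma-\{l\}$ inertia acts unipotently. Indeed, once $\barr|_{G_{F_v}}$ is trivial every lift is tame, and the eigenvalues of inertia have order dividing $\#k(v)^{n!}-1$.
\item Above $l$ the character $\det r\circ\Art$ kills the $l$-power roots of unity. For this it suffices that the local norm group meets $\mu_v$ trivially.
\end{itemize}

Next choose primes $p_1,p_2,p_3\equiv3\bmod4$, and put $E_i=\Q(\sqrt{-p_i})$. We arrange that $\Sigma$, the primes ramified in $E_0$, and $p_3$ split in $E_1$; that $p_1$ splits in $E_2$; and that $p_2$ splits in $E_3$. Put $F'=FE_0E_1E_2E_3$. Over $F'$ the representation $\barr$ is still generic, and $\barr(G_{F'(\zeta_l)})=\barr(G_{F(\zeta_l)})$. The base change of $\pi$ is cuspidal and $\imath$-ordinary. Let $S_r$ be the set of places above $\Sigma-\{l\}$, and choose $S_a$ as in (H4). Then (H1)--(H4) hold, and each $r|_{G_{F'}}$ is a point of $R$.
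\end{proof}

\subsection{Potential automorphy.}\label{pa}
We use Qian's theorem in the following form. Let $F$ be an imaginary CM field, let $\barr:G_F\to\GL_n(\overline{\mathbb F}_l)$ be continuous and semi-simple with $n\ge2$ and $l$ odd, and let $F_1$ be a number field. Then there is a Galois CM extension $E/\Q$, linearly disjoint from $F_1$, such that $\barr|_{G_{FE}}$ comes from an $\imath$-ordinary, regular algebraic, cuspidal representation. This is \cite[Theorem 1.1]{Qi}, with the extension as constructed in its proof and used for \cite[Theorem 1.4]{Qi}.

\begin{proof}[Proof of Theorem \ref{C}]
For $n=1$ class field theory gives an eigenvector in $\widetilde H^0$, so let $n\ge2$. The group $\barr(G_{F(\zeta_l)})$ is adequate by \cite[Proposition 2.1.2]{BLGGT}. Let $F_1/\Q$ be a Galois extension containing $\overline F^{\ker\barr}(\zeta_l)$ and the field to be avoided. Composing $F$ with a Galois extension of $\Q$ linearly disjoint from $F_1$ does not change $\barr(G_{F(\zeta_l)})$. By the Chebotarev density theorem it also preserves genericity. Make three such extensions in turn, enlarging $F_1$ each time. The first is imaginary quadratic, the second is Qian's, and the third is the one in the proof of Theorem \ref{B}.
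\end{proof}

\section{Compatible systems.}

\subsection{Compatible systems: residual representations.}

\begin{prop}\label{resid}
Let $\{r_\lambda\}$ be a weakly compatible system over a number field $F$. For $l$ in a set of Dirichlet density $1$, all $\lambda|l$ and all irreducible constituents $s$ of $r_\lambda$, the reduction $\overline s$ is generic and $\overline s|_{G_{F(\zeta_l)}}$ is irreducible.
\end{prop}

\begin{proof}
For $l$ in a set of density $1$ every such $\overline s$ is irreducible. This is proved in \cite{PSW} when $r_\lambda$ is irreducible, and in \cite[\S3]{DWW} in general. We shall discard only finitely many more $l$.

Suppose that $\overline s|_{G_{F(\zeta_l)}}$ is reducible. Then $\overline s\cong\overline s\otimes\psi$ for a non-trivial power $\psi$ of $\overline\epsilon$ of order at most $n$. For $l$ large, Fontaine--Laffaille theory applies at $v|l$. It shows that the characters of inertia in $\overline s$ are products of the fundamental characters of some common level, with exponents bounded independently of $l$. The same is then true of $\psi$. For $l$ large, such a product can have order at most $n$ only if all its exponents vanish. So $\psi$ is unramified at $v$. But $F(\zeta_l)/F$ is totally ramified at $v$, a contradiction.

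For genericity, let $G_\lambda^0$ be the identity component of the Zariski closure of the image of $\epsilon\oplus\Ind_{G_F}^{G_\Q}r_\lambda$. There is a finite Galois extension $F^0/\Q$ containing $F$ such that $G_{F^0}$ maps to $G_\lambda^0$ for all $\lambda$ \cite[Lemma 5.3.1]{BLGGT}. Consider the primes $q$ which split completely in $F^0$ and do not lie below $S$. For each, count the pairs $(i,j)$ with $\alpha_i=q\alpha_j$, where the $\alpha_i$ are the eigenvalues of $\Frob_q$ on the induced representation. Fix a $q$ for which this number is least.

Let $\lambda\nmid q$ and $v|q$, and take a maximal torus of $G_\lambda^0$ containing the semi-simple part of $\Frob_v$. Each relation $\alpha_i=q\alpha_j$ comes from a relation $\chi_i=\epsilon^{-1}\chi_j$ between weights of this torus. Otherwise a dense open subset of $G_\lambda^0$ would satisfy fewer relations, and so would some other Frobenius element.

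Suppose that $\chi_i$ and $\chi_j$ both occur in $s$, say in the irreducible $G_\lambda^0$-submodules $W$ and $W'$. By Clifford theory $W$ and $W'$ are conjugate under $G_F$, so they have the same dimension $w$. The character $\epsilon^w\det W/\det W'$ is trivial on the connected centre of $G^0_\lambda$, and so on $G_\lambda^0$. This is impossible, since $\det W$ and $\det W'$ are conjugate algebraic characters of $G_{F^0}$ and so have the same weight.

Hence $\alpha\ne q\beta$ for all eigenvalues $\alpha,\beta$ of $s(\Frob_v)$. The non-zero differences $\alpha_i-q\alpha_j$ are finitely many algebraic numbers, independent of $\lambda$, so they are units above almost all $l$.
\end{proof}

\subsection{Compatible systems: potential automorphy.}

\begin{proof}[Proof of Theorem \ref{A}]
Take the set of primes given by Proposition \ref{resid}, remove those less than $2(n+1)$, and apply Theorem \ref{C} to $s$. Choose $F'$ linearly disjoint from $\overline F^{\ker\overline s}$, so that $s|_{G_{F'}}$ stays irreducible.
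\end{proof}

\begin{cor}\label{anyfield}
Let $\{r_\lambda\}$ be a weakly compatible system over an arbitrary number field $E$. There is a finite order character $\psi$ of $G_E$ with the following property. For $l$ in a set of Dirichlet density $1$, all $\lambda|l$ and all irreducible constituents $s$ of $r_\lambda$, the representation $\Ind_{G_E}^{G_\Q}(s\otimes\psi)$ is irreducible and becomes $l$-adically automorphic over a CM field.
\end{cor}

\begin{proof}
Choose a prime $q$ which splits completely in $E$ and does not lie below $S$. Choose $\psi$ ramified at exactly one place above $q$. For $\lambda\nmid q$, Mackey's criterion and the action of inertia at $q$ show that $\Ind(s\otimes\psi)$ is irreducible. Apply Theorem \ref{A} to the weakly compatible system $\{\Ind(r_\lambda\otimes\psi)\}$ over $\Q$.
\end{proof}

\appendix
\section{}

\subsection{Nilpotent matrices.}
Here $k$ is an algebraically closed field of characteristic $l$, and $\nu=m(m-1)/2$. Call $(A,B)$ a {\em nilpotent pair} if every linear combination of the $m\times m$ matrices $A$ and $B$ is nilpotent. The first lemma is a version of the isotropy of the global nilpotent cone \cite{La,Gi}, for the projective line with three marked points. We give a proof valid in any characteristic.

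\begin{lem}\label{pair}
Let $O_0$ and $O_1$ be nilpotent conjugacy classes. The nilpotent pairs in $O_0\times O_1$ form a variety of dimension at most $\nu+(\dim O_0+\dim O_1)/2$.
\end{lem}

\begin{proof}
A nilpotent matrix $A$ is orthogonal to its centralizer under the trace form. So $\vartheta([X,A])=\tr(AX)$ defines a $1$-form on its conjugacy class. Up to sign $d\vartheta$ is the Kirillov form, which is non-degenerate.

Let $(A_0,A_1)$ be the generic point of an irreducible component, with function field $\mathcal K$. Put $A_\infty=-A_0-A_1$, and let $O_\infty$ be its class. We show that $\sum_i\vartheta(\partial A_i)=0$ for every derivation $\partial$ of $\mathcal K/k$, where $i$ runs over $0,1,\infty$. The component is then generically isotropic in $O_0\times O_1\times O_\infty$. As $\dim O_\infty\le2\nu$, the lemma will follow.

The matrix of differentials $\theta=A_0\,dz/z+A_1\,dz/(z-1)$ is nilpotent, with residue $A_i$ at $z=i$. Choose a complete flag over $\mathcal K(z)$ which it strictly lowers. This extends to a map $\mathcal F$ from $\mathbb P^1_{\mathcal K}$ to the flag variety, and $A_i$ strictly lowers $\mathcal F(i)$. The derivative $Y=\partial\mathcal F$ is a global section of $\mathfrak{gl}_m/\mathfrak b_{\mathcal F}$. So $\tr(\theta Y)$ is a well defined differential, with at most simple poles at $0,1,\infty$. The residue theorem gives $\sum_i\tr(A_iY(i))=0$.

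It remains to see that $\tr(A_iY(i))=\vartheta(\partial A_i)$. Write $A_i=gJg^{-1}$, with $g\in\GL_m(\mathcal K)$ and $J$ constant and strictly upper triangular. By the Bruhat decomposition $\mathcal F(i)=gu\mathcal F_0$, with $u$ upper triangular and $\mathcal F_0$ a constant flag. Then
\[ \tr(A_iY(i))=\tr(A_i\,\partial g\,g^{-1})+\tr(J\,\partial u\,u^{-1})=\vartheta(\partial A_i)+0. \qedhere \]
\end{proof}

\begin{lem}\label{chain}
Let $q>1$ be a power of $l$. Given $m\times m$ matrices $A_0,\dots,A_{d-1}$, let $A_d$ be obtained from $A_0$ by raising its entries to the power $q$. The tuples for which every $(A_i,A_{i+1})$ is a nilpotent pair form a variety of dimension at most $d\nu$.
\end{lem}

\begin{proof}
Work at the generic point of a component, with function field $\mathcal K$. Let $O_i$ be the class of $A_i$, so that $O_d=O_0$, and let $J\in O_d$ be in Jordan form. By Lemma \ref{pair} and homogeneity, the elements of $O_i$ forming a nilpotent pair with a given element of $O_{i+1}$ have dimension at most $\nu+(\dim O_i-\dim O_{i+1})/2$. These bounds add up to $d\nu$. So the variety $\Phi$ of chains of nilpotent pairs $(B_0,\dots,B_d)$, with $B_i\in O_i$ and $B_d=J$, has dimension at most $d\nu$.

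The entries of $A_d$ lie in the subfield $\mathcal K^q$, so $A_d=gJg^{-1}$ with $g\in\GL_m(\mathcal K^q)$. The matrices $g^{-1}A_ig$ form a point of $\Phi$. Their entries generate a subfield $\mathcal K'$ of transcendence degree at most $d\nu$ over $k$. Since $\mathcal K=\mathcal K'\mathcal K^q$, we have $\Omega_{\mathcal K/\mathcal K'}=0$. Hence $\mathcal K$ is algebraic over $\mathcal K'$.
\end{proof}

\end{document}
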